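# Variance of the second-class particle in planar asymmetric exclusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X_t$ be the second-class particle of a stationary finite-range exclusion process on $\mathbb Z^2$ with nonzero drift. We show that, at every density, the variance of $X_t$ along the drift is of exact order $t(\log t)^{2/3}$. When the asymmetry acts along one line, we find the limiting constant and prove that the density field has a Gaussian scaling limit.

## 1. Introduction

Let $p\ge0$ be a finitely supported function on $\mathbb Z^2$, with $p(0)=0$, whose support generates the group $\mathbb Z^2$ and whose drift $m=\sum_z zp(z)$ is nonzero. Let $\eta_t$ be the exclusion process with generator
$$Lf(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,[f(\eta^{xy})-f(\eta)],$$
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. We start it from the Bernoulli measure $\nu$ of density $\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$ and $v=(1-2\rho)m$.

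Two copies that use the same clocks and differ initially only at the origin disagree at a single site $X_t$, the second-class particle. It satisfies $\operatorname{cov}(\eta_0(0),\eta_t(x))=\chi\,\mathbb P(X_t=x)$.

Write $x^\parallel,x^\perp$ for orthonormal coordinates along and across $m$. We call $p$ *axial* if $p(z)=p(-z)$ for every $z$ not parallel to $m$. The nearest-neighbour lattice gas driven along a coordinate axis is axial. Our principal theorem determines how fast $X_t$ spreads.

**Theorem 1.1.** *Define $\sigma^2=\sum_zp(z)(z^\perp)^2$ and $K_0=\big(3\chi|m|^2/(2\pi\sigma)\big)^{2/3}$. As $t\to\infty$:*

(i) *$\operatorname{var}(X_t^\parallel)\asymp t(\log t)^{2/3}$ and $\operatorname{var}(X_t^\perp)\asymp t$;*

(ii) *if $p$ is axial, then $\operatorname{var}(X_t^\parallel)\sim K_0\,t(\log t)^{2/3}$.*

Here $\asymp$ means that the ratio stays between two positive constants.

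The quantity $\operatorname{var}(X_t^\parallel)/(2t)$ is the bulk diffusivity. Van Beijeren, Kutner and Spohn [2] predicted in 1985 that it grows like $t^{1/3}$ in dimension one and like $(\log t)^{2/3}$ in dimension two. Balázs and Seppäläinen [1] proved the first law for nearest-neighbour jumps. Theorem 1.1 proves the second.

*Laplace transform bounds.* Earlier planar results concern $\tilde\psi(\lambda)=\int_0^\infty e^{-\lambda t}\psi(t)\,dt$, where $\psi(t)=\operatorname{var}(X_t^\parallel)$. Landim, Quastel, Salmhofer and Yau [12] obtained $\lambda^2\tilde\psi(\lambda)\ge c|\log\lambda|^{1/2}$. For $p(e_1)=1$, $p(\pm e_2)=1/2$ and $\rho=1/2$, Yau [16] proved
$$\lambda^2\tilde\psi(\lambda)=|\log\lambda|^{2/3}\exp\big(O\big((\log\log|\log\lambda|)^2\big)\big).$$
To our knowledge this has remained the best estimate for planar exclusion. It leaves an unbounded factor undetermined and is averaged in time, although upper bounds can be transferred to fixed times; see Quastel and Valkó [14]. For Yau's model, Theorem 1.1 gives $\psi(t)\sim t\,(3\log t/(8\pi))^{2/3}$.

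*Gaussian fluctuations.* The continuum analogue of our process is the planar stochastic Burgers equation. For that equation, De Gaspari and Haunschmid-Sibitz [6] proved Yau's estimate with smaller errors. Cannizzaro, Moulard and Toninelli [4] then obtained sharp asymptotics and a Gaussian scaling limit. Their model has a Gaussian invariant measure and no exclusion rule. For exclusion, the Gaussian limit is known in dimensions three and higher [5].

Let $\Theta_t$ be the linear map that multiplies $x^\parallel$ by $(K_0t)^{-1/2}(\log t)^{-1/3}$ and $x^\perp$ by $(\sigma^2t)^{-1/2}$. For real Schwartz functions $\phi$ and $\tau\ge0$, set
$$\mathcal Y^t_\tau(\phi)=\Big(\frac{\det\Theta_t}{\chi}\Big)^{1/2}\sum_x\phi\big(\Theta_t(x-v\tau t)\big)\,(\eta_{\tau t}(x)-\rho).$$

**Theorem 1.2.** *Let $p$ be axial. As $t\to\infty$, the finite-dimensional distributions of $\mathcal Y^t$ converge to those of the centred Gaussian process with covariance*
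$$\mathbb E\,\mathcal Y_\tau(\phi)\mathcal Y_{\tau'}(\phi')=\langle\phi,e^{|\tau-\tau'|\Delta/2}\phi'\rangle_{L^2(\mathbb R^2)}.$$
*Moreover, $\Theta_t(X_t-vt)$ converges in law to a standard normal vector.*

*Technique.* Deligiannidis and Utev [7] showed that the variance of a stationary sum is regularly varying, with index in $(0,2)$, exactly when the spectral measure has the corresponding regular variation at the origin. They rescale the measure, extract a limit by Helly's principle, and identify the limit from an integral transform. The variance of $X_t$ also has a spectral measure. Their argument therefore takes us from the Laplace transform to fixed times, with no loss and no monotonicity assumption.

To estimate the transform we use the continued fraction over polynomial degrees from [12, 16]. One step of this fraction replaces a multiplicative error by its square root. We arrange the removal of the exclusion rule, degree by degree, so that its cost is damped in the same way. A loss of $e^{Cn^2}$ at degree $n$ is then harmless.

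*Occupation times.* At density $1/2$, the variance of the time for which a site is occupied is also conjectured to be of order $t(\log t)^{2/3}$; see [3]. Sethuraman [15] proved a lower bound of order $t\log\log t$ in the Laplace sense. For recent work on reversible exclusion, see [11]. Our estimates settle this conjecture too.

**Proposition 1.3.** *If $\rho=1/2$, then $\operatorname{var}\big(\int_0^t\eta_u(0)\,du\big)\asymp t(\log t)^{2/3}$. If $p$ is also axial, the ratio of the two sides tends to $K_0/|m|^2$.*

Section 2 develops the estimates first and then deduces these three statements.

## 2. Proofs

Constants $c,C>0$ depend only on $p$ and $\rho$, and $C_n$ denotes a constant of the form $e^{Cn^2}$. Their values may change from line to line. Inequalities between operators are inequalities of quadratic forms.

*Auxiliary results.* The first lemma adapts the argument of [7].

**Lemma 2.1.** *Let $g>0$ be slowly varying at infinity, and let*
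$$\psi(t)=\int_{[0,\infty)}\frac{2(1-\cos ty)}{y^2}\,G(dy)\tag{1}$$
*for a positive measure $G$ with $\int(1+y^2)^{-1}G(dy)<\infty$. If $\lambda^2\tilde\psi(\lambda)\asymp g(1/\lambda)$ as $\lambda\to0$, then $\psi(t)\asymp tg(t)$ as $t\to\infty$. The same implication holds with $\sim$ in place of $\asymp$.*

*Proof.* Define $G_t(dy)=tG(dy/t)/[g(t)(1+y^2)]$. For $u>0$,
$$\frac{(u/t)^2\tilde\psi(u/t)}{g(t)}=\int\frac{2u(1+y^2)}{u^2+y^2}\,G_t(dy),\qquad \frac{\psi(t)}{tg(t)}=\int f\,dG_t,$$
where $f(y)=2(1-\cos y)(1+y^2)/y^2$ is bounded and continuous on $[0,\infty)$.

Taking $u=1$ bounds the mass of $G_t$. Hence every sequence $t\to\infty$ has a subsequence along which $G_t$ converges weakly on $[0,\infty]$. There are constants $0<c_1\le c_2<\infty$ such that every limit $G_\infty$ satisfies
$$c_1\le\int\frac{2u(1+y^2)}{u^2+y^2}\,G_\infty(dy)\le c_2\qquad(u>0).$$
Letting $u\to\infty$ gives $G_\infty(\{\infty\})=0$, and letting $u\to0$ gives $G_\infty([0,1])>0$. Thus $\int f\,dG_t\to\int f\,dG_\infty\in(0,\infty)$ along the subsequence. This proves the first claim.

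For the second, $c_1=c_2=1$. Uniqueness of the Stieltjes transform gives $G_\infty(dy)=dy/[\pi(1+y^2)]$, and then $\int f\,dG_\infty=1$. ∎

We next recall the decomposition by degree used in [12, 16]. Let $s$ and $a$ be the even and odd parts of $p$, and put $\xi_x=(\eta(x)-\rho)/\sqrt\chi$. Expand $f\in L^2(\nu)$ as $\sum_\Omega f(\Omega)\prod_{x\in\Omega}\xi_x$ over finite sets $\Omega$. Let $\mathcal H_n$ be the subspace with $|\Omega|=n$, and $P_n$ the projection onto it.

The identity $\xi_x^2=1+(1-2\rho)\chi^{-1/2}\xi_x$ gives $L=S+A_0+A_+-A_+^*$ on local functions, where
$$\begin{aligned}
Sf(\Omega)&=\sum_{x\in\Omega,\,y\notin\Omega}s(y-x)\,[f(\Omega\cup\{y\}\setminus\{x\})-f(\Omega)],\\
A_+f(\Omega)&=-2\sqrt\chi\sum_{x,y\in\Omega}a(y-x)f(\Omega\setminus\{x\}).
\end{aligned}$$
The operator $A_0$ is antisymmetric, and is given by the formula for $S$ with $(1-2\rho)a$ in place of $s$. To follow the moving frame, define
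$$Vf(\Omega)=(1-2\rho)\sum_za(z)f(\Omega+z).$$
This operator is bounded and antisymmetric, preserves degree, and commutes with $e^{tL}$.

From now on $0<\lambda\le1$, and $N\ge1/\lambda$ is an integer. Let $\mathcal G_N$ be the compression of $\lambda-L+V$ to $\mathcal H_1\oplus\dots\oplus\mathcal H_N$. Then $\|\mathcal G_N^{-1}\|\le1/\lambda$. Local functions form a core for $L$ [13], and on each centred local function $\mathcal G_N$ eventually agrees with $\lambda-L+V$. Consequently
$$\mathcal G_N^{-1}f\to(\lambda-L+V)^{-1}f\qquad(N\to\infty,\ f\in\mathcal H_n,\ n\ge1).\tag{2}$$

To use Fourier analysis we allow particles to coincide. Let $\mathcal F_n$ be the space of symmetric functions on $(\mathbb Z^2)^n$, with $\|F\|^2=\frac1{n!}\sum_x|F(x)|^2$. Let $D$ be the set of tuples with a repeated entry. Restriction to $D^c$ defines $r:\mathcal F_n\to\mathcal H_n$, and $r^*$ is extension by zero.

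As in [12], we also use an extension by averaging. Put $\mathcal Ef=f$ off $D$. For $x\in D$, let $\mathcal Ef(x)$ be the average of $f(y)$ over the tuples $y\notin D$ with $|y_j-x_j|\le n$ for all $j$. Define
$$Q=I-\mathcal Er,\qquad T_n=r^*(\lambda-S-A_0+V)r+Q^*Q,\qquad A=r^*A_+r.$$
Since $r\mathcal E=I$ and $Q\mathcal E=0$, the vector $w=\mathcal E\mathcal G_N^{-1}f$ satisfies $rw=\mathcal G_N^{-1}f$ and
$$T_nw_n-Aw_{n-1}+A^*w_{n+1}=r^*f_n\quad(1\le n\le N),\qquad w_0=w_{N+1}=0.\tag{3}$$

Write $\hat F(k)=\sum_xe^{-ik\cdot x}F(x)$, where $k=(k_1,\dots,k_n)$. Each momentum is reduced to $(-\pi,\pi]^2$ and integrated against normalized Lebesgue measure. A function of $k$ also denotes the corresponding Fourier multiplier. Put
$$\alpha(q)=\sum_za(z)\sin(q\cdot z),\qquad\gamma(q)=\sum_z|a(z)|\,|q\cdot z|.$$
In every degree, define
$$\omega=\sum_{j,z}s(z)(1-\cos(k_j\cdot z)),\qquad H=\sum_j(k_j^\parallel)^2,\qquad\Gamma=\sum_j\gamma(k_j)^2,$$
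$$\mu=\lambda+|k|^2,\qquad\ell=\log(e+1/\mu),\qquad\Lambda=\tfrac12K_0\ell^{2/3}H,$$
$$M_\theta=\lambda+\omega+\theta\Lambda,\qquad M=M_1.$$
We have $\omega\asymp|k|^2$ and $H+\Gamma\le C\omega$. If $p$ is axial, then also $\Gamma\le CH$. The aim is to show that the system (3) behaves like the multiplier $M$.

Call $F$ *$\delta$-low* if $\hat F$ vanishes for $|k|>\delta$. We always take $\delta\le5\sqrt n$; at this value every function is $\delta$-low. Let $R_0$ be the range of $p$. Let $D_1$ consist of the tuples with two entries within distance $2n+R_0$. Let $D_2$ consist of those with $|x_i-x_j|\le R_0$ for two different pairs $\{i,j\}$.

Finally, let $F^{ij,z}$ be the restriction of $F$ to $\{x_j=x_i+z\}$. It is a function of $n-1$ variables, whose dual variable we call $\bar k$.

**Lemma 2.2.** *If $F$ is $\delta$-low, symmetric or not, then*
$$\|1_{D_1}F\|\le C_n\delta\|F\|,\qquad\|1_{D_2}F\|\le C_n\delta\,\||k|F\|,\qquad\||\bar k|^{1/4}F^{ij,z}\|\le C_n\||k|F\|.$$

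*Proof.* The transform of $F^{12,z}$ at $\bar k=(u,k_3,\dots)$ is $\int e^{iq\cdot z}\hat F(u-q,q,k_3,\dots)\,dq$. In this integral $|k|^2\asymp|q|^2+|\bar k|^2$. The first and third bounds follow from Cauchy–Schwarz and
$$\int_{|q|\le\delta}dq\le C\delta^2,\qquad\int\frac{dq}{|q|^2+|\bar k|^2}\le C\log(2+1/|\bar k|).$$
For two constraints we integrate over two momenta, and use
$$\iint_{|q|,|q'|\le\delta}\frac{dq\,dq'}{|q|^2+|q'|^2}\le C\delta^2.$$
Summing over the constraints that define $D_1$ and $D_2$ costs a factor $C_n$. ∎

For a bounded operator $B$ whose real part is bounded below by a positive constant, set
$$B^\flat=\tfrac12(B+B^*),\qquad B^\sharp=B^*(B^\flat)^{-1}B.$$
Then $(B^{-1})^\flat=(B^\sharp)^{-1}$, and
$$B^\sharp=B^\flat+(B-B^\flat)^*(B^\flat)^{-1}(B-B^\flat)\ge B^\flat.\tag{4}$$
Such pairs of forms are familiar from variational principles for convection–diffusion [10].

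**Lemma 2.3.** *We have $C_n^{-1}M_0\le T_n^\flat\le T_n^\sharp\le C_nM_0$. For $\delta$-low $F$,*
$$\|M_0^{-1/2}(T_n-M_0)F\|\le C_n\delta^{1/2}\|M_0^{1/2}F\|,\tag{5}$$
*and the same bound holds for $T_n^*$.*

*Proof.* Suppose $y,y'\notin D$ and $|y_j-y'_j|\le Cn$ for all $j$. The partial bijection $y_j\mapsto y'_j$ splits into cycles and chains. Ignore the cycles, and move the particles of each chain in turn, starting from its front. This turns the set $\{y_j\}$ into $\{y'_j\}$ by at most $n$ transpositions of sites at distance at most $Cn$. Each of these is a product of at most $Cn$ transpositions of sites whose difference lies in the support of $s$.

Thus the increment of $\mathcal Ef$ along a jump from $x$ is an average of sums of at most $Cn^2$ increments of $f$ along allowed jumps. All coordinates stay within $Cn^2$ of those of $x$, so each allowed jump is used by at most $(Cn^2)^{2n}$ tuples $x$. Similarly $\|\mathcal Ef\|\le C_n\|f\|$. Hence
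$$\|M_0^{1/2}\mathcal Ef\|^2\le C_n\langle f,(\lambda-S)f\rangle.$$
Since $F=\mathcal ErF+QF$ and $M_0\le Cn$, we obtain $M_0\le C_nT_n^\flat$.

We prove (5) separately for the symmetric and antisymmetric parts, which also covers $T_n^*$. The symmetric part is
$$T_n^\flat-M_0=-\lambda1_D-(\omega+r^*Sr)+Q^*Q.$$
The bracket is the part of the Dirichlet form of $\omega$ that comes from jumps with an endpoint in $D$. Both this form and $QF$ involve only increments of $F$ based in $D_1$. Increments of $F$ are $\delta$-low, so the first bound of Lemma 2.2 gives (5) for all three terms.

For the antisymmetric part, $r^*(A_0-V)r=(1-2\rho)1_{D^c}(U-Y)$, where
$$U=i\Big[\sum_j\alpha(k_j)-\alpha\Big(\sum_jk_j\Big)\Big],\qquad YF(x)=\sum_{i<j}a(x_j-x_i)\,[F(x^{i\to j})-F(x^{j\to i})].$$
Here $x^{i\to j}$ is $x$ with $x_i$ replaced by $x_j$, so $Y$ collects the forbidden jumps. Write
$$1_{D^c}(U-Y)F=UF-YF-\sum_{i<j}1_{\{x_i=x_j\}}UF+F_2.$$
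The remainder $F_2$ is supported on $D_2$, and $|F_2|\le n^2|UF|+|YF|$. We test each term against $F'$, normalized so that $\||k|F\|=\||k|F'\|=1$.

Since $\alpha(q)=m\cdot q+O(|q|^3)$, we have $|U|\le C_n|k|^3$. The first term therefore contributes at most $C_n\delta$.

On $\{x_j=x_i+z\}$, the bracket in $YF$ is an increment of the $2\delta$-low function $F^{ij,0}$. By Lemma 2.2, $\|YF\|\le C_n\delta^{3/4}$ and
$$|\langle F',YF\rangle|\le C_n\max_{i,j,z}\||\bar k|^{1/4}(F')^{ij,z}\|\,\||\bar k|^{3/4}F^{ij,0}\|\le C_n\delta^{1/2}.$$

Since $\alpha$ is odd, we also have $|U|\le C_n|\bar k|$ for each pair $i<j$. Hence $|U|\le C_n|\bar k|^{1/4}|k|^{9/4}$, and $\||\bar k|^{-1/4}(UF)^{ij,0}\|\le C_n\delta^{5/4}$. The third bound of Lemma 2.2, applied to $F'$, now controls the third term.

Finally, $|\langle F',F_2\rangle|\le\|1_{D_2}F'\|\,\|F_2\|\le C_n\delta^{3/4}$. This proves (5).

Taking $\delta=5\sqrt n$ gives $\|M_0^{-1/2}T_nM_0^{-1/2}\|\le C_n$, and therefore $T_n^\sharp\le C_nM_0$. ∎

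We turn to $A$. It equals $1_{D^c}\mathcal A$, where $\mathcal A:\mathcal F_n\to\mathcal F_{n+1}$ is given by
$$\mathcal AF(x)=-2\sqrt\chi\sum_{i\ne j}a(x_j-x_i)F\big((x_l)_{l\ne i}\big).$$
In Fourier variables,
$$\widehat{\mathcal AF}(k)=-2i\sqrt\chi\sum_{j<j'}\big(\alpha(k_j)+\alpha(k_{j'})\big)\hat F\big(k_j+k_{j'},(k_l)_{l\ne j,j'}\big).\tag{6}$$
Let $k^{j,q}$ be $k$ with $k_j$ replaced by the two entries $q$ and $k_j-q$. For a symmetric multiplier $W$ in degree $n+1$, define a multiplier in degree $n$ by
$$Z[W](k)=2\chi|m|^2\sum_j(k_j^\parallel)^2\int W(k^{j,q})\,dq.$$

**Lemma 2.4.** *Let $0\le W\le1/M_0$, let $F,F'\in\mathcal F_n$, and let $\Phi\in\mathcal F_{n+1}$ be $\delta$-low. Then*
$$|\langle F',(\mathcal A^*W\mathcal A-Z[W])F\rangle|\le C_n\|\Gamma^{1/2}F'\|\,\|\Gamma^{1/2}F\|,\tag{7}$$
$$|\langle\Phi,(\mathcal A-A)F\rangle|\le C_n\delta\,\|M_0^{1/2}\Phi\|\,\|\Gamma^{1/2}F\|.\tag{8}$$
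*In particular,*
$$A^*WA\le2Z[W]+C_n\Gamma,\qquad Z[W]\le2A^*WA+C_n\Gamma.\tag{9}$$

*Proof.* The mean value theorem gives
$$|\alpha(q)+\alpha(u-q)|\le\gamma(u),\qquad|\alpha(q)+\alpha(u-q)-m\cdot u|\le C\gamma(u)(|q|^2+|u|^2).$$
Expand $\langle\mathcal AF',W\mathcal AF\rangle$ by (6). The terms in which the same pair is merged in both factors give the multiplier
$$2\chi\sum_j\int\big(\alpha(q)+\alpha(k_j-q)\big)^2W(k^{j,q})\,dq.$$
Because $W(k^{j,q})\le C/(|q|^2+|k_j|^2)$, this equals $Z[W]+O(\Gamma)$.

For the other terms we use a bound from the theory of planar point interactions [8]. The kernel $(|q|^2+|q'|^2)^{-1}$ defines a bounded operator on $L^2(\mathbb R^2)$, by Schur's test with the function $|q|^{-1}$. Put $\Psi(u,\dots)=\gamma(u)|\hat F(u,\dots)|$, and define $\Psi'$ likewise from $F'$.

For the pairs $\{1,2\}$ and $\{1,3\}$, fix $u=k_1+k_2+k_3$. For the pairs $\{1,2\}$ and $\{3,4\}$, fix $u=k_1+k_2$ and $u'=k_3+k_4$. Up to constants, the respective integrands are bounded by
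$$\frac{\Psi(u-k_3,k_3,\dots)\,\Psi'(u-k_2,k_2,\dots)}{|k_2|^2+|k_3|^2},\qquad\frac{\Psi(u,k_3,u'-k_3,\dots)\,\Psi'(u',k_1,u-k_1,\dots)}{|k_1|^2+|k_3|^2}.$$
Apply the kernel bound in the two variables of the denominator, and Cauchy–Schwarz in the others. By symmetry this proves (7).

The function $(\mathcal A-A)F=1_D\mathcal AF$ is supported on $D_2$, because $a(0)=0$. Also $\|\mathcal AF\|\le C_n\|\Gamma^{1/2}F\|$ by (6). Lemma 2.2 now gives (8). Combining (7) with (8) at $\delta=5\sqrt{n+1}$ gives (9). ∎

The next lemma produces both the square root and the constant $K_0$.

**Lemma 2.5.** *Put $Z_\theta=Z[1/M_\theta]$. Then:*

(a) *$Z_\theta\le C\theta^{-1/2}\Lambda$ for all $\theta>0$;*

(b) *$\theta^{-1/2}\Lambda\le C(Z_\theta+H)$ for all $\theta\ge1$;*

(c) *for fixed $\theta>0$, $Z_\theta=(\theta^{-1/2}+o(1))\Lambda$ uniformly as $\mu\to0$.*

*Proof.* We estimate $I=\int dq/M_\theta(k^{j,q})$, with $\mu$ and $\ell$ evaluated at $k$. Note that $\lambda+|k^{j,q}|^2\asymp\mu+|q|^2$.

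Divide the domain into the shells $4^{-i-1}<\mu+|q|^2\le4^{-i}$, $i\ge1$, and give the remaining region the index $i=0$. On shell $i$ we have $|q^\perp|\le C2^{-i}$ and
$$M_\theta(k^{j,q})\ge c\big(4^{-i}+\theta(1+i)^{2/3}(q^\parallel)^2\big).$$
Integrating first in $q^\parallel$, the shell contributes at most $C\theta^{-1/2}(1+i)^{-1/3}$. Only indices $i\le C\ell$ occur, which proves (a).

Part (b) is trivial if $\ell$ is bounded or $\theta\ge\ell^{4/3}$. Otherwise, for $1\le i\le\frac14\log_2(1/\mu)$, consider the disjoint rectangles
$$2^{-i-1}<q^\perp\le2^{-i},\qquad|q^\parallel|\le2^{-i}\theta^{-1/2}i^{-1/3}.$$
Here $\theta i^{2/3}\mu\le C\ell^2\mu\le C4^{-i}$, so $M_\theta(k^{j,q})\le C4^{-i}$. Each rectangle contributes at least $c\theta^{-1/2}i^{-1/3}$, and (b) follows.

For (c), fix a small $\varepsilon>0$. By the shell bound, the complement of $\{\mu^{1-\varepsilon}\le|q|^2\le\mu^\varepsilon\}$ contributes $O(\varepsilon^{2/3}\ell^{2/3}+1)$. On this annulus, put $y=\log|q|^{-2}$. Then $y\to\infty$ and $\mu\ell=o(|q|^2)$ uniformly, so
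$$M_\theta(k^{j,q})=(1+o(1))\big(\sigma^2(q^\perp)^2+\theta K_0y^{2/3}(q^\parallel)^2\big).$$
Integrating in polar coordinates and then letting $\varepsilon\to0$, we get
$$I\sim\frac1{4\pi\sigma\sqrt{\theta K_0}}\int_0^\ell y^{-1/3}dy=\frac{3\ell^{2/3}}{8\pi\sigma\sqrt{\theta K_0}}=\frac{K_0\,\ell^{2/3}}{4\chi|m|^2\sqrt\theta}.\tag{10}$$
This proves (c). ∎

We now solve (3) by elimination from the top degree. Define
$$B_N=T_N,\qquad B_n=T_n+A^*B_{n+1}^{-1}A.$$
Inductively $B_n^\flat\ge T_n^\flat$, so the inverses exist. With $w'_{N+1}=0$, the solution is
$$w'_n=B_n^{-1}(r^*f_n-A^*w'_{n+1}),\qquad w_n=w'_n+B_n^{-1}Aw_{n-1}.\tag{11}$$
In particular $P_1\mathcal G_N^{-1}P_1=B_1^{-1}$. The two forms associated with $B_n$ satisfy
$$B_n^\flat=T_n^\flat+A^*(B_{n+1}^\sharp)^{-1}A,\qquad B_n^\sharp\le T_n^\sharp+A^*(B_{n+1}^\flat)^{-1}A.\tag{12}$$
The equality is immediate. For the inequality, write $\|F\|_K^2=\langle F,KF\rangle$. Cauchy–Schwarz gives
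$$|\langle F',B_nF\rangle|\le\|F'\|_{T_n^\flat}\|F\|_{T_n^\sharp}+\|AF'\|_{(B_{n+1}^\sharp)^{-1}}\|AF\|_{(B_{n+1}^\flat)^{-1}}.$$
Apply Cauchy–Schwarz to this sum, and take the supremum over $\|F'\|_{B_n^\flat}=1$.

**Lemma 2.6.** *For all $n\le N$, we have $C_n^{-1}M\le B_n^\flat\le B_n^\sharp\le C_nM$.*

*Proof.* Lemmas 2.3 and 2.5, together with (9), give for $\theta\ge1$
$$T_n^\sharp+A^*M_{1/\theta}^{-1}A\le C_nM_{\sqrt\theta},\qquad T_n^\flat+A^*M_\theta^{-1}A\ge C_n^{-1}M_{1/\sqrt\theta}.\tag{13}$$
Let $\theta_n$ be the least number $\theta\ge1$ such that $\Lambda\le\theta B_n^\flat$. Since $B_n^\flat\ge T_n^\flat\ge C_n^{-1}M_0$ and $\lambda\ge1/N$,
$$B_n^\flat\ge C_n^{-1}M_{1/\theta_n},\qquad\theta_n\le C_n\log(e+N).$$
These constants come from Lemma 2.3 alone, so they do not accumulate with the depth.

Two applications of (12) and (13) give, for $n+2\le N$,
$$B_{n+1}^\sharp\le C_nM_{\sqrt{\theta_{n+2}}},\qquad\theta_n\le C_n\theta_{n+2}^{1/4}.$$
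Iterate until the index is $N-1$ or $N$, where $\log\theta_j\le Cj^2$. We obtain
$$\log\theta_n\le C\sum_{i\ge0}4^{-i}(n+2i)^2\le Cn^2.$$
This is the lower bound. The upper bound follows from (12) and (13) when $n<N$, and from Lemma 2.3 when $n=N$. ∎

For the next two lemmas $p$ is axial. Let $\Pi_\delta$ be the multiplier $1_{\{\mu\le\delta^2\}}$. Consider families of operators between fixed degrees, indexed by $(\lambda,N)$. Call such a family $K$ *negligible* if it is uniformly bounded and
$$\sup_{\lambda,N}\big(\|K\Pi_\delta\|+\|\Pi_\delta K\|\big)\to0\qquad(\delta\to0).$$
Negligibility is preserved by sums, products, adjoints and multiplication by uniformly bounded multipliers.

It also behaves well under inversion. Suppose $b-W$ is negligible, $W$ is a multiplier, and both $b$ and $W$ have uniformly bounded inverses. Then $b^{-1}-W^{-1}$ is negligible, because
$$b^{-1}-W^{-1}=b^{-1}(W-b)W^{-1}=W^{-1}(W-b)b^{-1}.$$
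Write $B\approx B'$ if $M^{-1/2}(B-B')M^{-1/2}$ is negligible. By Lemma 2.3, $M_0^{-1/2}T_nM_0^{-1/2}-1$ is negligible. The rules above then give $T_n^\flat\approx M_0\approx T_n^\sharp$.

Put $J=M^{-1/2}A\Lambda^{-1/2}$ and $J_0=M^{-1/2}\mathcal A\Lambda^{-1/2}$. Since $\Gamma\le C\ell^{-2/3}\Lambda$, Lemmas 2.4 and 2.5 show that both extend to uniformly bounded operators. By (8), $J-J_0$ is negligible. For fixed $\varepsilon>0$, (7) with $W=(1-\Pi_\varepsilon)/M$ gives
$$\sup_{\lambda,N}\|(1-\Pi_\varepsilon)J_0\Pi_\delta\|\to0\qquad(\delta\to0),\tag{14}$$
because $Z[W]\le C\varepsilon^{-2}H$.

**Lemma 2.7.** *Fix $\beta,\theta>0$. Suppose that $B\approx\beta M_\theta$ in degree $n+1$, and that $B^\flat$ is bounded below by a fixed positive multiple of $M$. Then*
$$\Lambda^{-1/2}A^*B^{-1}A\Lambda^{-1/2}-\beta^{-1}\theta^{-1/2}$$
*is negligible.*

*Proof.* Put $b=M^{-1/2}BM^{-1/2}$ and $W=M/(\beta M_\theta)$, so that $b^{-1}-W$ is negligible. We must estimate $J^*b^{-1}J\Pi_\delta$.

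First replace $J\Pi_\delta$ by $\Pi_\varepsilon J_0\Pi_\delta$, using (14). Next replace $b^{-1}\Pi_\varepsilon$ by $\Pi_\varepsilon W$, and $J^*\Pi_\varepsilon$ by $J_0^*\Pi_\varepsilon$. Finally remove $\Pi_\varepsilon$, again by (14). The errors vanish in norm as $\delta\to0$ and then $\varepsilon\to0$.

We are left with $J_0^*WJ_0\Pi_\delta$. By (7) and Lemma 2.5(c), this equals $\beta^{-1}\theta^{-1/2}\Pi_\delta+o(1)$. The same argument applies to $B^*$. ∎

**Lemma 2.8.** *For each fixed $n$, we have $B_n\approx M$.*

*Proof.* Fix $l>n$, and let $K=C_l$ be the constant of Lemma 2.6 in degree $l$. We may assume $N\ge l$, since otherwise $\lambda>1/l$ and $\Pi_\delta=0$ for small $\delta$. Define $\underline B_l=K^{-1}M$ and $\overline B_l=KM$, and for $j<l$ set
$$\underline B_j=T_j^\flat+A^*\overline B_{j+1}^{-1}A,\qquad\overline B_j=T_j^\sharp+A^*\underline B_{j+1}^{-1}A.$$
By (12), $\underline B_j\le B_j^\flat\le B_j^\sharp\le\overline B_j$. By (13), all these operators are comparable to $M$, with constants depending on $l$. Repeated use of Lemma 2.7 gives
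$$\underline B_n\approx M_{1/\theta},\qquad\overline B_n\approx M_\theta,\qquad\theta=K^{2^{n+1-l}}.$$

Put $b=M^{-1/2}B_nM^{-1/2}$. For unit vectors $F=\Pi_\delta F$, it follows that both $\langle F,b^\sharp F\rangle$ and $\langle F,(b^\flat)^{-1}F\rangle$ are at most $\theta+o(1)$ as $\delta\to0$. By (4),
$$b^\sharp+(b^\flat)^{-1}-2=(b-b^\flat)^*(b^\flat)^{-1}(b-b^\flat)+(b^\flat-1)(b^\flat)^{-1}(b^\flat-1).$$
Since $b^\flat\le C_n$, we deduce
$$\|(b-b^\flat)F\|^2+\|(b^\flat-1)F\|^2\le C_n(\theta-1)+o(1).$$
This controls both $(b-1)\Pi_\delta$ and $(b^*-1)\Pi_\delta$. Finally, $\log\theta\le Cl^22^{n+1-l}\to0$ as $l\to\infty$. ∎

**Remark 2.9.** Axiality enters only through the bound $\Gamma\le CH$. Without it, the error in (7) has a transverse part of the same order as $\omega$. For such rates we obtain the exact order of growth, but we prove neither a limiting constant nor Theorem 1.2.

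*Proof of the main results.* Theorem 1.1 and Proposition 1.3 use the resolvent in degree one. Theorem 1.2 uses every degree.

*Proof of Theorem 1.1.* All our operators commute with translations, so $B_1$ is a multiplier. By (2), $1/B_1$ converges in measure, as $N\to\infty$, to
$$R(\lambda,k)=\int_0^\infty e^{-\lambda t}\,\mathbb E\exp\big(ik\cdot X_t-it(1-2\rho)\alpha(k)\big)\,dt.$$
In degree one $Q=0$ and $A_0=V$, so $B_1=\lambda+\omega+A^*B_2^{-1}A$. Lemmas 2.4–2.6 give
$$|R|\asymp\operatorname{Re}R\asymp\frac1M,\qquad\operatorname{Re}\frac1R-\lambda\asymp\omega+\Lambda,\qquad\Big|\frac1R-\lambda\Big|\le C(\omega+\Lambda).\tag{15}$$
For axial $p$, Lemmas 2.7 and 2.8 give in addition
$$1/R=\lambda+\omega+(1+o(1))\Lambda\qquad(\mu\to0).\tag{16}$$
These estimates hold first for almost every $k$, and then for every $k\in(-\pi,\pi)^2$ by continuity.

Let $u$ be a unit vector. The particle $X_t$ makes bounded jumps at bounded rates, so we may expand $R(\lambda,\varepsilon u)$ at $\varepsilon=0$ with $\lambda$ fixed. By the last bound in (15), the linear term vanishes for every $\lambda\le1$. Hence $\mathbb EX_t=vt$. With $\psi(t)=\operatorname{var}(u\cdot X_t)$, the expansion gives
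$$1/R(\lambda,\varepsilon u)-\lambda=\tfrac12\varepsilon^2\lambda^2\tilde\psi(\lambda)+o(\varepsilon^2).$$
Therefore (15) yields
$$\lambda^2\tilde\psi(\lambda)\asymp1+(u^\parallel)^2|\log\lambda|^{2/3}.$$
For axial $p$ and $u=m/|m|$, (16) yields $\lambda^2\tilde\psi(\lambda)\sim K_0|\log\lambda|^{2/3}$.

It remains to check (1). The function $t\mapsto\mathbb Ee^{ik\cdot X_t}$, extended to negative times by conjugation, is positive definite. Indeed, it is the limit, over growing squares $\Omega$, of the covariance functions of the stationary processes
$$(\chi|\Omega|)^{-1/2}\sum_{x\in\Omega}e^{ik\cdot x}(\eta_t(x)-\rho).$$
It follows that
$$\psi(|t|)=\lim_{\varepsilon\to0}2\varepsilon^{-2}\Big(1-\operatorname{Re}\mathbb Ee^{i\varepsilon u\cdot(X_{|t|}-v|t|)}\Big)$$
is negative definite. It is also even, continuous and zero at the origin. The Lévy–Khintchine formula gives (1), and Lemma 2.1 completes the proof. ∎

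For the density field we need the different degrees to decouple.

**Lemma 2.10.** *Let $p$ be axial and fix $j,n\ge1$. As $\lambda\to0$ and $\delta\to0$, uniformly over $\delta$-low unit vectors $F\in\mathcal F_n$,*
$$\big\|\lambda P_j(\lambda-L+V)^{-1}rF-1_{\{j=n\}}\,r\,\lambda M^{-1}F\big\|\to0.$$

*Proof.* Put $h=(\lambda/M)^{1/2}$, $b_i=M^{-1/2}B_iM^{-1/2}$ and $J'=M^{-1/2}AM^{-1/2}$. We claim that, as $\lambda\to0$ and uniformly in $N$,
$$\|(b_i^{-1}-1)h\|+\|h(b_i^{-1}-1)\|+\|hJ'\|\to0\tag{17}$$
in each fixed degree.

Since $\|(1-\Pi_\varepsilon)h\|\le C\sqrt\lambda/\varepsilon$, the first two terms vanish by Lemma 2.8. For the third, note that $\|hJ'\|\le\|hJ\|$, and that $\Pi_\varepsilon J_0=\Pi_\varepsilon J_0\Pi_{2\varepsilon}$ by (6). Thus
$$hJ=h(1-\Pi_\varepsilon)J+h\Pi_\varepsilon(J-J_0)+\Pi_\varepsilon hJ_0\Pi_{2\varepsilon}.$$
For $W=\lambda/M^2$ we have $Z[W]\le CH$. By (7), the last term has norm $O(|\log\varepsilon|^{-1/3})$. Letting $\lambda\to0$ and then $\varepsilon\to0$ proves (17).

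Apply (11) with $f=rF$. By Lemma 2.2, $r^*f=F+o(1)$. Let $\bar w_i$ and $\bar w'_i$ denote $w_i$ and $w'_i$ multiplied by $(\lambda M)^{1/2}$. Then $\bar w'_i=0$ for $i>n$, and (17) gives $\bar w'_n=hF+o(1)$. For $i<n$, descending induction and (17) give
$$\bar w'_i=-b_i^{-1}J'^*\bar w'_{i+1}=o(1).$$
Now use $\bar w_i=\bar w'_i+b_i^{-1}J'\bar w_{i-1}$. We get $\bar w_i=o(1)$ for $i<n$, then $\bar w_n=hF+o(1)$, and $\bar w_i=O(1)$ for each fixed $i>n$.

Since $\lambda w_j=h\bar w_j$, this gives the desired estimate for $j\le n$. For $j>n$, we have $\lambda w_j=hb_j^{-1}J'\bar w_{j-1}=o(1)$ by (17). Apply $r$ and let $N\to\infty$, using (2). ∎

*Proof of Theorem 1.2.* As in [4], we pass from resolvents to finite-dimensional distributions. The variance of $\mathcal Y^t_\tau(\phi)$ tends to $\|\phi\|^2$, so it suffices to treat real Schwartz functions with compactly supported Fourier transform.

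Let $\mathcal K$ be the space of sequences of symmetric functions $F_n\in L^2((\mathbb R^2)^n)$, $n\ge0$, with squared norm $\sum_n\|F_n\|^2/n!$. Let $\mathcal L$ act as $\Delta/2$ in each degree, and put $\mathcal L_t=t(L-V)$. Define a contraction $j_t:L^2(\mathbb R^2)\to\ell^2(\mathbb Z^2)$ by
$$\widehat{j_t\phi}(k)=(\det\Theta_t)^{-1/2}\hat\phi(\Theta_t^{-1}k).$$
For our test functions and large $t$, Poisson summation gives $j_t\phi(x)=(\det\Theta_t)^{1/2}\phi(\Theta_tx)$. The maps $rj_t^{\otimes n}$ together define a contraction $\iota_t:\mathcal K\to L^2(\nu)$.

We claim that, for every $F\in\mathcal K$,
$$\|(1-\mathcal L_t)^{-1}\iota_tF-\iota_t(1-\mathcal L)^{-1}F\|\to0.\tag{18}$$
With $\lambda=1/t$ and $k_j=\Theta_t\zeta_j$, we have $tM\to1+|\zeta|^2/2$ locally uniformly in $\zeta$. By Lemma 2.10 and density, (18) holds after projection onto any fixed degree.

To control high degrees, it suffices to take $F=\mathbf e(\phi):=((i\phi)^{\otimes n})_{n\ge0}$, since these vectors span a dense subspace of $\mathcal K$. Put $g=j_t\phi$ and $f_t=\exp(i\sum_xg(x)\xi_x)$. We have $\iota_t\mathbf e(\phi)=\prod_x(1+ig(x)\xi_x)$ and
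$$\mathbb E\big[e^{-ig(x)\xi_x}(1+ig(x)\xi_x)\big]=1+\tfrac12g(x)^2+O(|g(x)|^3).$$
Since $\|g\|_\infty\to0$ and $\|g\|\to\|\phi\|$, independence gives
$$\|f_t-e^{-\|\phi\|^2/2}\iota_t\mathbf e(\phi)\|\to0.\tag{19}$$

Let $\partial_yf$ be the change in $f$ when $\eta(y)$ is changed from $0$ to $1$. Two coupled copies differing initially at $y$ differ at time $u$ at one site, whose law is that of $y+X_u$. Also $|\partial_xf_t|\le|g(x)|/\sqrt\chi$. Jensen's inequality therefore gives, for all $u\ge0$,
$$\sum_nn\|P_ne^{uL}f_t\|^2=\chi\sum_y\|\partial_ye^{uL}f_t\|^2\le\sum_y\mathbb E\,g(y+X_u)^2=\|g\|^2.$$
The operator $e^{-uV}$ is unitary and preserves degree. Hence the part of $(1-\mathcal L_t)^{-1}f_t$ above degree $l$ has norm at most $\|\phi\|/\sqrt l$. Together with (19), this proves (18).

We now use the Trotter–Kato theorem for varying spaces [9, Chapter 1, Theorem 6.1]. For strongly continuous contraction semigroups and uniformly bounded maps $\iota_t$, it shows that (18) implies
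$$\|e^{\tau\mathcal L_t}\iota_tF-\iota_te^{\tau\mathcal L}F\|\to0\qquad(F\in\mathcal K,\ \tau\ge0).\tag{20}$$
Here $e^{\tau\mathcal L}\mathbf e(\phi)=\mathbf e(\phi_\tau)$, where $\phi_\tau=e^{\tau\Delta/2}\phi$.

In each fixed degree, and for $|k|=O(t^{-1/2})$, the operator $e^{\tau tV}$ acts through the multiplier
$$\exp\Big(i\tau t(1-2\rho)\alpha\Big(\sum_jk_j\Big)\Big)=\exp\Big(i\tau t\,v\cdot\sum_jk_j\Big)+O(t^{-1/2}).$$
Asymptotically it is thus translation by $v\tau t$. Bounded lattice-scale shifts change $j_t\phi$ by $o(1)$ in $\ell^2$, so shifts may be rounded to lattice points. Using (19), (20) and translation invariance, we obtain in $L^2$
$$\mathbb E\Big[e^{i\mathcal Y^t_{\tau'+\tau}(\phi)}\,\Big|\,\eta_u,\ u\le\tau't\Big]=\exp\Big(i\mathcal Y^t_{\tau'}(\phi_\tau)-\tfrac12\big(\|\phi\|^2-\|\phi_\tau\|^2\big)\Big)+o(1).$$
The limiting Gaussian process satisfies this identity exactly. Applying it successively, starting from the latest time, and ending with (19), proves convergence of all joint characteristic functions.

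Finally, (20) in degree one shows that the characteristic function of $\Theta_t(X_t-vt)$ converges locally in $L^2$ to $e^{-|\zeta|^2/2}$. This implies convergence in law. ∎

*Proof of Proposition 1.3.* Let $\psi(t)$ be the variance of the occupation time. It has the form (1) by Bochner's theorem. Since $\rho=1/2$, we have $V=0$, and so
$$\lambda^2\tilde\psi(\lambda)=2\chi\int\operatorname{Re}R(\lambda,q)\,dq.$$
The degree-two multiplier $M(q,-q)$ is comparable to the degree-one multiplier $M(q)$. Their ratio tends to $2$ on $\{\lambda^{1-\varepsilon}\le|q|^2\le\lambda^\varepsilon\}$. The calculation leading to (10), with $k=0$, therefore gives
$$2\chi\int\frac{dq}{M(q)}\sim\frac{K_0}{|m|^2}\,|\log\lambda|^{2/3}.$$
By (15), $\lambda^2\tilde\psi(\lambda)$ has the same order. For axial $p$ it has the same asymptotics by (16), because for each fixed $\delta>0$ the region $|q|>\delta$ contributes a bounded amount. Lemma 2.1 gives both assertions. ∎

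## References

[1] Balázs, M. and Seppäläinen, T. (2010). Order of current variance and diffusivity in the asymmetric simple exclusion process. *Ann. of Math.* **171** 1237–1265.

[2] van Beijeren, H., Kutner, R. and Spohn, H. (1985). Excess noise for driven diffusive systems. *Phys. Rev. Lett.* **54** 2026–2029.

[3] Bernardin, C., Gonçalves, P. and Sethuraman, S. (2016). Occupation times of long-range exclusion and connections to KPZ class exponents. *Probab. Theory Related Fields* **166** 365–428.

[4] Cannizzaro, G., Moulard, Q. and Toninelli, F. (2025). Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension. arXiv:2501.00344.

[5] Chang, C.-C., Landim, C. and Olla, S. (2001). Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$. *Probab. Theory Related Fields* **119** 381–409.

[6] De Gaspari, D. and Haunschmid-Sibitz, L. (2024). $(\log t)^{2/3}$-superdiffusivity for the 2d stochastic Burgers equation. *Electron. J. Probab.* **29**.

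[7] Deligiannidis, G. and Utev, S. (2013). Variance of partial sums of stationary sequences. *Ann. Probab.* **41** 3606–3616.

[8] Dell'Antonio, G. F., Figari, R. and Teta, A. (1994). Hamiltonians for systems of $N$ particles interacting through point interactions. *Ann. Inst. H. Poincaré Phys. Théor.* **60** 253–290.

[9] Ethier, S. N. and Kurtz, T. G. (1986). *Markov Processes: Characterization and Convergence.* Wiley, New York.

[10] Fannjiang, A. and Papanicolaou, G. (1994). Convection enhanced diffusion for periodic flows. *SIAM J. Appl. Math.* **54** 333–408.

[11] Gu, C., Yang, L. and Zhao, L. (2026). Scaling limit of additive functionals for reversible non-gradient exclusion process: critical cases. arXiv:2606.13442.

[12] Landim, C., Quastel, J., Salmhofer, M. and Yau, H.-T. (2004). Superdiffusivity of asymmetric exclusion process in dimensions one and two. *Comm. Math. Phys.* **244** 455–481.

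[13] Liggett, T. M. (1985). *Interacting Particle Systems.* Springer, New York.

[14] Quastel, J. and Valkó, B. (2008). A note on the diffusivity of finite-range asymmetric exclusion processes on $\mathbb Z$. In *In and Out of Equilibrium 2*, Progr. Probab. **60** 543–549. Birkhäuser, Basel.

[15] Sethuraman, S. (2006). Superdiffusivity of occupation-time variance in 2-dimensional asymmetric exclusion processes with density $\rho=1/2$. *J. Stat. Phys.* **123** 787–802.

[16] Yau, H.-T. (2004). $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. *Ann. of Math.* **159** 377–405.
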